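\documentclass[a4paper,11pt]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\def\bR{\mathbb R}\def\bZ{\mathbb Z}\def\bE{\mathbb E}\def\bP{\mathbb P}
\def\cA{\mathcal A}\def\cB{\mathcal B}\def\cC{\mathcal C}\def\cF{\mathcal F}
\def\cL{\mathcal L}\def\cT{\mathcal T}\def\fF{\mathfrak F}\def\fa{\mathfrak a}
\def\eps{\varepsilon}\def\ph{\varphi}\def\vr{\varrho}\def\la{\langle}\def\ra{\rangle}
\def\Var{\operatorname{Var}}\def\Cov{\operatorname{Cov}}
\def\Spec{\operatorname{Spec}}\def\ran{\operatorname{ran}}

\title{Bogoliubov's Excitation Spectrum in the Thermodynamic Limit\\ with a Weak Symmetry Breaking Field}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
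\maketitle

\begin{abstract}
A three dimensional Bose gas with repulsive pair interaction is coupled to a gauge symmetry breaking field, which may be arbitrarily weak compared with the interaction. We prove that at low density its whole low-lying energy-momentum spectrum is given by Bogoliubov theory, with errors that are uniform in the volume. In particular, Landau's criterion holds in the thermodynamic limit, with the sharp critical velocity. The field is removed only after the dilute limit.
\end{abstract}

\section{Introduction and main result}

Let $\Lambda=(\bR/L\bZ)^3$ be a torus of side $L\ge1$, with dual lattice $\Lambda^*=(2\pi/L)\bZ^3$. On the bosonic Fock space over $L^2(\Lambda)$ we study the operator
\begin{equation}\label{H}
H=\int a_x^*(-\Delta-\mu)a_x\,dx+\frac12\iint V_N(x-y)\,a_x^*a_y^*a_ya_x\,dxdy-\nu\sqrt N\int(a_x+a_x^*)\,dx .
\end{equation}
Here $V_N$ is the periodization of $N^2V(Nx)$, and $V\in L^3(\bR^3)$ is a non-zero, non-negative, radial potential of compact support. Its scattering length $\fa$ is given by $8\pi\fa=\int Vf_0$, where $(-2\Delta+V)f_0=0$ and $f_0\to1$ at infinity. The last term, with $\nu>0$, is the source by which Bogoliubov defines quasi-averages \cite{B2}; see also \cite{LSY}. We set
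\[ g=8\pi\fa,\qquad \mu=g-\nu . \]
With this choice the ground state has $N(1+o(1))$ particles per unit volume (see Section \ref{s:K}).

For $L=1$, \eqref{H} has the Gross-Pitaevskii scaling. In this paper $L$ is independent of $N$. After a dilation by $N$, \eqref{H} describes a gas with the fixed potential $V$ in a box of side $NL$, with density close to $\rho=N^{-2}$, chemical potential $(8\pi\fa-\nu)\rho$ and source $\nu\rho^{3/2}$. Thus $L\to\infty$ at fixed $N$ is the thermodynamic limit at fixed density, and $N\to\infty$ is the dilute limit. The ratio $\nu/g$ compares the field with the interaction.

For the canonical gas with $L=1$ and no field, Boccato, Brennecke, Cenatiempo and Schlein \cite{BBCS} proved that the low-lying excitation energies converge to sums of the Bogoliubov energies $(|p|^4+16\pi\fa p^2)^{1/2}$. Brennecke, Caporaletti and Schlein \cite{BCS} extended this to boxes in which $L$ grows as a small power of $N$. Bogoliubov's prediction \cite{B1}, however, concerns the thermodynamic limit. Only there do arbitrarily small momenta occur, so that the dispersion can be called linear.

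We remove the restriction on the volume, in the presence of the field. The Bogoliubov dispersion of \eqref{H} and the corresponding spectrum at total momentum $p\in\Lambda^*$ are
\[
\eps(p)=\sqrt{(p^2+\nu)^2+16\pi\fa\,(p^2+\nu)},
\]
\[
\Spec_B(p)=\Big\{\sum_{i=1}^n\eps(p_i):\ n\ge1,\ p_i\in\Lambda^*,\ \sum_{i=1}^np_i=p\Big\}.
\]
For large $N$, the operator $H$ has discrete spectrum and a unique ground state $\Psi$, with energy $E_0$. Let $\Spec(p)$ be the set of non-zero eigenvalues of $H-E_0$ in the sector of total momentum $p$.

\begin{theorem}\label{main}
Let $V$ be as above. For all $\nu,\zeta,\delta>0$ there is $N_0$ such that the following holds for all $N\ge N_0$, all $L\ge1$ and all $p\in\Lambda^*$.
\begin{itemize}
\item[i)] Every point of $\Spec(p)\cap[0,\zeta]$ is within distance $\delta$ of $\Spec_B(p)$.
\item[ii)] Every point of $\Spec_B(p)\cap[0,\zeta]$ is within distance $\delta$ of $\Spec(p)$.
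\end{itemize}
\end{theorem}

Part i) concerns all eigenvectors, however complicated. It says that in arbitrarily large boxes there is no low-lying spectrum besides Bogoliubov's. This is the information required by Landau's criterion for superfluidity \cite{Lan}.

\begin{cor}\label{landau}
For all $\nu,\zeta,\delta>0$ and all sufficiently large $N$,
\begin{equation}\label{LC}
\min\Spec(p)\ge\min\Big\{\zeta,\ (1-\delta)\max\big(\eps(0),\sqrt{16\pi\fa}\,|p|\big)\Big\}\qquad\text{for all }L\ge1,\ p\in\Lambda^*.
\end{equation}
The velocity is sharp: if $p_L\in\Lambda^*$ converges to $p\in\bR^3$ as $L\to\infty$, then
\begin{equation}\label{triple}
\lim_{\nu\to0}\ \limsup_{N\to\infty}\ \limsup_{L\to\infty}\ \big|\min\Spec(p_L)-\sqrt{16\pi\fa}\,|p|\big|=0 .
\end{equation}
\end{cor}

{\it Remark:} The field opens the gap $\eps(0)$, but the slope in \eqref{LC} is independent of $\nu$ and comes from the interaction alone. In the original units it is the speed of sound $\sqrt{16\pi\fa\rho}$.

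{\it Remark:} The threshold $N_0$ depends on $\nu$. We do not prove Landau's criterion for $\nu=0$ at fixed density, which is the form conjectured by Cornean, Derezi\'nski and Zi\'n \cite{CDZ}. The proof also gives no rate of convergence, and it does not cover hard cores.

Bogoliubov's spectrum was first derived in the mean-field regime, by Seiringer \cite{Sei}; see also \cite{GS,LNSS}. Derezi\'nski and Napi\'orkowski \cite{DN} allowed the volume to grow, at a rate limited by the mean-field parameter. The theorem of \cite{BBCS} was extended to traps in \cite{BSS,NT}. In the thermodynamic limit, the Lee-Huang-Yang formula is known \cite{YY,FS}, and the dispersion relation appears in the free energy bound of \cite{HHNST}. Recent preprints of OpenAI \cite{O1,O2} prove condensation and Bogoliubov's momentum distribution for dilute hard spheres. These thermodynamic results concern quantities per unit volume, with errors that are small but extensive, so they do not locate individual excited levels. Volume-independent spectral results exist for perturbations of gapped lattice systems, for example \cite{Ya}. We know of no earlier determination of the low-lying energy-momentum spectrum of a dilute continuum gas that is uniform in the volume, with or without a field.

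We now describe the proof. The unitary transformations of \cite{BBCS} need a bound on the total number of particles outside the condensate, and here that number is proportional to the volume. We use the Feynman-Kac formula instead, in which $E_0$ cancels exactly. Because of the source, world lines begin and end, and they form a classical gas with a repulsive pair interaction. This gas is far from the regime of the Mayer expansion. A typical line has about $g/\nu$ collisions, and for $\nu<g$ the activity of a line grows exponentially with its length. Three observations replace an expansion.

First, the Mayer kernel of two lines converges in operator norm to a positive operator, proportional to the scattering length. By a Bochner identity, the gas of lines of bounded length then satisfies a Poincar\'e inequality, in any volume and in any repulsive background. The identity is due to Kondratiev and Lytvynov \cite{KL} and to Boudou, Caputo, Dai Pra and Posta \cite{BCDP}. That a positive definite Mayer function gives a gap at every activity was observed by Kondratiev, Kuna and Ohlerich \cite{KKO}.

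Second, short lines fill every region in which a long line could profit from the chemical potential. If we integrate them out, the remaining lines have exponentially decaying conditional intensities, for every configuration. The Bochner identity then applies once more.

Third, the operation $D$ of adding a line acts as an annihilation operator: it lowers the birth-and-death energy by at least one unit in the dilute limit. A low-energy eigenvector of $H$, divided by $\Psi$, has bounded birth-and-death energy, so it is nearly exhausted by finitely many applications of $D$. This maps it isometrically into the Euclidean Fock space of Bogoliubov theory, where its energy can be read off. The argument iterates a covariance formula of Helffer-Sj\"ostrand type \cite{HS} (see \cite{W} for point processes). It is modelled on the chaos expansion of the Poisson process \cite{LP}.

Section \ref{s:lines} introduces world lines. Section \ref{s:int} states three propositions on their conditional intensities. Section \ref{s:bd} contains the a priori bounds on excited states, Section \ref{s:fock} constructs the Fock space, and Section \ref{s:proof} proves Theorem \ref{main}. The propositions of Section \ref{s:int} are proved in Sections \ref{s:short} and \ref{s:K}, and the two-body problem is treated in Appendix \ref{s:two}.

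\section{World lines}\label{s:lines}

Throughout, $N$ is large. Constants $C,c>0$ and errors $o(1)$, as $N\to\infty$, may depend on $V,\nu,\zeta$ and on fixed auxiliary parameters. They are uniform in $L$, in the time horizon $T$ and in all configurations. The dependence of a constant on a cutoff $\ell$ is shown by a subscript.

We identify Fock space with the space of square integrable functions of finite sets $X\subset\Lambda$, so that $(a_x\Psi)(X)=\Psi(X+x)$. Two particles in a Neumann cube of suitable side of order $1/N$ have energy at least $cN^2$. Dividing $\Lambda$ into such cubes shows that kinetic and interaction energy together dominate $cN^2$ times the particle number, up to a constant depending on $N$ and $L$. Hence $H$ is bounded below and has compact resolvent. Its semigroup improves positivity, so $\Psi$ is unique, positive and translation invariant.

A \emph{line} is a continuous map $\gamma:[t_-,t_+]\to\Lambda$. We call $[t_-,t_+]$ its lifetime and $|\gamma|=t_+-t_-$ its length. Let $W_{x,t}$ be the law of two-sided Brownian motion with generator $\Delta$ which is at $x$ at time $t$, and let $h_t$ be the heat kernel of $\Lambda$. Put
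\[
\lambda(d\gamma)=N\,1_{t_-<t_+}\,dt_-dt_+\,dx\,W_{x,t_-}(d\gamma),\qquad
\lambda_{x,t}(d\gamma)=1_{t_-<t<t_+}\,dt_-dt_+\,W_{x,t}(d\gamma).
\]
On the lines alive at time $t$ we have $\lambda=N\,dx\,\lambda_{x,t}$. The interaction and the Mayer kernel are
\[
\Phi(\gamma,\gamma')=\int V_N(\gamma_t-\gamma'_t)\,dt,\qquad m=1-e^{-\Phi}\le\Phi,
\]
where the integral runs over the common lifetime. For a finite family $\eta$ of lines, $\Phi(\gamma,\eta)=\sum_{\gamma'\in\eta}\Phi(\gamma,\gamma')$.

Let $\bP_T$ be the Gibbs point process of lines with lifetime in $[-T,T]$, with activity $\nu^2e^{\mu|\gamma|}\lambda(d\gamma)$ and pair interaction $\Phi$. Let $X_t$ be the set of positions at time $t$. Expanding $e^{-tH}$ in the source and using the Feynman-Kac formula (cf.\ \cite{Gin}), we identify the law of $(X_t)$. It is that of the stationary Markov process $\bP_\infty$ with semigroup $\Psi^{-1}e^{-t(H-E_0)}\Psi$, conditioned on $X_{\pm T}=\emptyset$.

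If $\Omega$ is the vacuum, then $\Psi_T=e^{-T(H-E_0)}\Omega$ satisfies $0\le\Psi_T\le\Psi/\Psi(\emptyset)$ and converges to $\Psi(\emptyset)\Psi$. So on a fixed time interval, and for fixed $N$ and $L$, the density of $\bP_T$ with respect to $\bP_\infty$ is bounded and tends to $1$ in $L^1$. We always take $T>N$ so large that the two laws of $(X_t)_{|t|\le N}$ differ by at most $1/N$ in total variation.

Let $\chi_\ell$ be the indicator of $|\gamma|\le\ell$, and $\theta_\ell$ the indicator that the lifetime lies in $[-\ell,\ell]$. Since $\|V_N\|_1\le C/N$ and $\|V_N\|_3\le CN$, the function $\kappa(s)=\|h_s*V_N\|_\infty$ satisfies
\begin{equation}\label{kato}
\kappa(s)\le C\min\big\{N(1+s^{-1/2}),\,N^{-1}(1+s^{-3/2})\big\},\quad
\int_0^\ell\kappa\,ds\le C_\ell,\quad\int_0^\ell s\kappa\,ds\le\frac{C_\ell}N .
\end{equation}
Let $\gamma$ be any line, let $\vr\ge0$, and let $\sigma,\sigma'$ be lines living respectively before and after a common time. Then
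\begin{align}
\int\vr\,\Phi(\gamma,\cdot)\,d\lambda&\le\|V\|_1\,|\gamma|\,\sup_{x,t}\int\vr\,d\lambda_{x,t},\label{K1}\\
\int\chi_\ell\,\Phi(\gamma,\cdot)\,d\lambda_{x,t}&\le C_\ell,\qquad
\int\chi_\ell\,\Phi(\sigma,\cdot)\Phi(\sigma',\cdot)\,d\lambda\le C_\ell/N.\label{K2}
\end{align}

For $\ph\in L^2(\Lambda)$ set $(I_t\ph)(\gamma)=N^{-1/2}\ph(\gamma_t)$ if $\gamma$ is alive at $t$, and $0$ otherwise. The space-time density of a function $\xi$ of a line is
\[
(U\xi)(x,t)=(I_t^*\xi)(x)=\sqrt N\int\xi\,d\lambda_{x,t}.
\]
The operator $U\chi_\ell:L^2(\lambda)\to L^2(\Lambda\times\bR)$ has norm at most $\ell^{3/2}$. The next lemma, proved in Appendix \ref{s:two}, is the only place where the scattering length enters.

\begin{lemma}\label{two}
Regard $m$ as an integral operator on $L^2(\lambda)$. For every $\ell$ we have $\|\chi_\ell(m-gU^*U)\chi_\ell\|=o(1)$.
\end{lemma}

Next we recall the Bochner identity. Consider a point process on a set of lines of finite measure. Suppose that it has a density $\pi>0$ with respect to $d\eta=\sum_k\lambda^{\otimes k}/k!$, and that its conditional intensity $\vr^\eta(\gamma)=\pi(\eta+\gamma)/\pi(\eta)$ is bounded. For \emph{marked lines} $\Gamma=(\gamma_1,\dots,\gamma_n)$, the Palm expectation $\bE_\Gamma$ is the average over $\eta$ with weight $\pi(\eta+\Gamma)$. Define
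\[
\cF_n=L^2\big(\pi(\eta+\Gamma)\,\lambda^{\otimes n}(d\Gamma)\,d\eta\big),\qquad
(D\xi)(\Gamma,\gamma;\eta)=\xi(\Gamma;\eta+\gamma)-\xi(\Gamma;\eta).
\]
Thus $D$ maps $\cF_n$ to $\cF_{n+1}$. Let $\cL=D^*D$, and let $P=\bE_\Gamma$ be the projection onto its kernel. On $L^2(\vr^\eta\lambda)$, whose norm we denote by $\|\cdot\|_\eta$, define the self-adjoint operator
\[
(K_\eta\xi)(\gamma)=\int(\vr^\eta-\vr^{\eta+\gamma})\,\xi\,d\lambda .
\]
Given operators $O_\eta$ on $L^2(\vr^\eta\lambda)$, we write $O_i$ for the operator on $\cF_n$ that acts on the variable $\gamma_i$, with $\eta$ replaced by $\eta+\sum_{j\ne i}\gamma_j$.

\begin{lemma}[\cite{KL,BCDP,KKO}]\label{boch}
On $\cF_n$ we have $D\cL=(\cL+1+K_{n+1})D$. If $K_\eta\ge-1/2$ for all $\eta$, then the Poincar\'e inequality $\|(1-P)\xi\|^2\le2\|D\xi\|^2$ holds. It holds also for each fixed $\Gamma$.
\end{lemma}
\begin{proof}
Fixing $\Gamma$ reduces the claim to $n=0$. We have
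\[(D^*\xi)(\eta)=\sum_{\gamma'\in\eta}\xi(\gamma';\eta-\gamma')-\int\vr^\eta\,\xi(\cdot\,;\eta)\,d\lambda.\]
Adding $\gamma$ to $\eta$ changes this by
\[
\xi(\gamma;\eta)+(K_\eta\xi)(\gamma)+\sum_{\gamma'\in\eta}D\xi(\gamma',\gamma;\eta-\gamma')-\int\vr^{\eta+\gamma}D\xi(\cdot,\gamma;\eta)\,d\lambda .
\]
For $\xi=DF$ the function $D\xi$ is symmetric, and the last two terms equal $\cL\xi$. This proves the identity. It implies $\|\cL F\|^2\ge\frac12\la F,\cL F\ra$, which gives the gap. These computations are valid on vectors for which all moments of $\#\eta$ are finite. They form a core, because $D$ and $\cL-\#\eta$ are bounded relative to $(\#\eta+1)^{1/2}$.
\end{proof}

\section{Conditional intensities}\label{s:int}

Given $\ell_0$, let $\cB$ be the set of lines of length at most $\ell_0$ whose lifetime does not meet $[-3,3]$. Let $\cA$ be its complement. We write a configuration of $\bP_T$ as $\eta+\omega$, with $\eta\subset\cA$ and $\omega\subset\cB$. Note that $(X_t)_{|t|\le3}$ is a function of $\eta$.

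A \emph{background} is any finite family $\eta$ of lines. Let $\bE^\eta$ denote expectation in the Gibbs process $\omega$ of $\cB$-lines in $[-T,T]$ with activity $\nu^2e^{\mu|\gamma|-\Phi(\gamma,\eta)}\lambda$. For a line $\gamma$ in $[-T,T]$ put
\[
w^\eta(\gamma)=e^{\mu|\gamma|-\Phi(\gamma,\eta)}\,\bE^\eta e^{-\Phi(\gamma,\omega)},\qquad \vr^\eta=\nu^2w^\eta ,
\]
and extend these functions by zero to other lines. Let $Z^\eta(x;t,t')$ be the $W_{x,t}$-expectation of $w^\eta$, evaluated on the path between the times $t$ and $t'$. Both $t'>t$ and $t'<t$ are allowed. If a line is cut into two pieces $\sigma,\sigma'$, then
\begin{equation}\label{fact}
w^\eta(\sigma\sigma')=w^\eta(\sigma)\,w^{\eta+\sigma}(\sigma').
\end{equation}

Under $\bP_T$, the process $\eta$ has conditional intensity $\vr^\eta$ on $\cA$. Unless stated otherwise, $\cF_n$, $D$, $K_\eta$ and $\bE_\Gamma$ refer to this process. We also put
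\[
\vr_\Gamma=\bE_\Gamma\,\vr^{\eta+\Gamma},\qquad \vr_*(\gamma)=\nu^2e^{-\nu|\gamma|}.
\]

\begin{prop}\label{p:tail}
There is $\ell_0$, depending only on $V$ and $\nu$, such that for all backgrounds
\begin{equation}\label{tail}
Z^\eta(x;t,t')\le Ce^{-c|t-t'|},\qquad \int(1+|\gamma|)^2\vr^\eta\,d\lambda_{x,t}\le C .
\end{equation}
Moreover, for lines in $[-T,T]$ with $|\gamma|\le\ell$,
\begin{equation}\label{comp}
c_\ell\,e^{-\Phi(\gamma,\eta)}\le\vr^\eta(\gamma)\le C_\ell\,e^{-\Phi(\gamma,\eta)},\qquad
\vr_\Gamma(\gamma)\ge c_\ell\,e^{-\Phi(\gamma,\Gamma)} .
\end{equation}
\end{prop}

We fix this $\ell_0$. On $L^2(\Lambda\times\bR)$ let
\[
B_\eta=U\vr^\eta1_\cB U^*,\qquad M_\eta=(1+gB_\eta)^{-1},
\]
so that $0\le B_\eta\le C$. The next proposition identifies $K_\eta$ as the interaction screened by the short lines. It also shows that densities respond weakly to the addition of a line.

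\begin{prop}\label{p:K}
The following bounds hold for all backgrounds.
\begin{itemize}
\item[a)] $\|K_\eta\|\le C$. For $\ell\ge\ell_0$, the non-negative operator $K^\ell_\eta=g\chi_\ell U^*M_\eta U\vr^\eta\chi_\ell$ on $L^2(\cA,\vr^\eta\lambda)$ satisfies $\|K_\eta-K_\eta^\ell\|\le C\ell^{-1/2}+o(1)$.
\item[b)] If $\xi=\chi_\ell\xi$, then for all $x,t$
\begin{equation}\label{slow}
\int_\cA\vr^\eta(\gamma')\,\Big|\int(\vr^{\eta+\gamma'}-\vr^\eta)\,\xi\,d\lambda_{x,t}\Big|^2\lambda(d\gamma')\le\frac{C_\ell}{\sqrt N}\int\vr^\eta|\xi|^2d\lambda_{x,t}.
\end{equation}
\end{itemize}
\end{prop}

By a), $K_\eta\ge-1/2$ for large $N$, so the Poincar\'e inequality holds on every $\cF_n$. The last proposition computes the mean intensities.

\begin{prop}\label{p:eq}
Fix $n,\ell,\delta$. Let $\Gamma$ consist of $n\ge0$ lines of $\cA$ living in $[-\ell,\ell]$, and let $\vartheta=\theta_\ell|\vr_\Gamma-\vr_*|$. Uniformly in $\Gamma$, $x$ and $t$,
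\begin{equation}\label{eq1}
\int dy\,h_\delta(x-y)\int\vartheta\,d\lambda_{y,t}=o(1).
\end{equation}
Moreover,
\begin{equation}\label{eq2}
\sup_{|s-t|\ge\delta}\|I_s^*\vartheta I_t\|=o(1),\qquad\|U\vartheta U^*\|=o(1).
\end{equation}
\end{prop}

We first deduce Theorem \ref{main} from these propositions, and prove them afterwards.

\section{Bounds on excited states}\label{s:bd}

\begin{prop}\label{p:ap}
Let $f\Psi$ be a normalized eigenvector of $H-E_0$ with eigenvalue $E\in(0,\zeta]$. Let $F^t=f(X_t)\in\cF_0$ for $|t|\le3$. If $T$ is large enough, depending on $N$, $L$ and $f$, then
\begin{gather}
|\bE F^t|+\big|\la F^s,F^t\ra-e^{-E|s-t|}\big|\le1/N,\label{cov}\\
\|DF^t\|^2\le C,\qquad\|(1-\theta_\ell)DF^t\|^2\le Ce^{-c\ell}.\label{ap}
\end{gather}
\end{prop}
\begin{proof}
Under $\bP_\infty$ the left side of \eqref{cov} vanishes, so \eqref{cov} follows by dominated convergence.

Up to the factor $e^{TE_0}$, the value $\Psi_T(X)$ is the partition function of lines in $[0,T]$, with one line issuing from each point of $X$ at time $0$. Adding a point $x$ adds one such line. Condition on all other lines except the $\cB$-lines. This shows that $\Psi_T(X+x)/\Psi_T(X)$ is an average over backgrounds of $\nu\sqrt N\int_0^TZ^\eta(x;0,s)\,ds$. By \eqref{tail}, letting $T\to\infty$,
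\begin{equation}\label{pin}
\Psi(X+x)\le C\sqrt N\,\Psi(X).
\end{equation}
Next, $2(1-e^{-tE})=\bE_\infty|f(X_t)-f(X_0)|^2$. On the right side keep only the paths with exactly one birth or death, divide by $2t$ and let $t\to0$. (For this limit, truncate $f$ first; truncation decreases differences.) We get
\[
E\ge\nu\sqrt N\iint\Psi(X)\Psi(X+x)\,|f(X+x)-f(X)|^2\,dx\,dX .
\]
On the other hand $\|DF^t\|^2=\bE\sum_{x\in X_t}|f(X_t)-f(X_t-x)|^2$, which converges as $T\to\infty$ to
\[\iint\Psi(X+x)^2\,|f(X+x)-f(X)|^2\,dx\,dX.\]
By \eqref{pin} this is at most $C\zeta$.

Finally, $DF^t(\gamma;\eta)$ vanishes unless $\gamma$ is alive at $t$, and it depends on $\gamma$ only through $x=\gamma_t$. Fix $\eta$, $x$ and the part $\sigma$ of $\gamma$ before time $t$. By \eqref{fact} and \eqref{tail},
\[Z^{\eta+\sigma}(x;t,t+s)\le Ce^{-cs}Z^{\eta+\sigma}(x;t,t+s')\qquad(0\le s'\le1\le s).\]
So the lines with $t_+>\ell$ carry a fraction at most $Ce^{-c\ell}$ of the mass of $\vr^\eta\lambda_{x,t}$. The same holds for $t_-<-\ell$.
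\end{proof}

\section{Construction of the Fock space}\label{s:fock}

Fix a sequence $N\to\infty$, with arbitrary $L\ge1$ and with $T$ as in Section \ref{s:lines}, and fix a free ultrafilter. The ultraproduct of a sequence of Hilbert spaces consists of the bounded sequences of vectors modulo null sequences, with the limiting inner product. Uniformly bounded sequences of operators act on it, and we denote them by the same letters. This device only serves to turn errors $o(1)$ into zero.

\subsection{The lowering relation}

Consider uniformly bounded families of operators $O_\eta$ between the spaces $L^2(\cA,\vr^\eta\lambda)$ and $L^2(\Lambda\times\bR)$. Call such a family \emph{slow} if
\[
\int_\cA\vr^\eta(\gamma)\,\|(O_{\eta+\gamma}-O_\eta)\xi\|_{\eta+\gamma}^2\,\lambda(d\gamma)\le o(1)\,\|\xi\|_\eta^2 .
\]
Products of slow families are slow. The family $\chi_\ell U^*$ does not depend on $\eta$. By \eqref{slow}, $U\vr^\eta\chi_\ell$ and $B_\eta$ are slow. By the resolvent identity $M_\eta$ is slow, and hence so is $K^\ell_\eta$. For $|t|\le3$ we also need the self-adjoint operators
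\begin{equation}\label{Ot}
(O^{t,\ell}_\eta\xi)(\gamma)=\theta_\ell(\gamma)\,1_{t_-<t<t_+}\int\theta_\ell(\gamma')\vr^\eta(\gamma')\big(\xi(\gamma)-\xi(\gamma')\big)\lambda_{\gamma_t,t}(d\gamma'),
\end{equation}
which annihilate functions of $\gamma_t$. They are slow by \eqref{slow}, because \eqref{comp} gives $\theta_\ell\vr^{\eta+\gamma}\le C_\ell\vr^\eta$.

If $O$ is slow and self-adjoint, then $\|DO_i-O_iD\|=o(1)$, and the same holds for $D^*$. Let $R=(1+\cL)^{-1}$. Since $R$, $DR$ and $DRD^*$ are contractions, $O_i$ commutes with $R$ and with $DR$ up to $o(1)$. By Proposition \ref{p:K} a), $K_i$ has the same property.

Let $\fF_n$ be the closure of the range of $R$ in the ultraproduct of the spaces $\cF_n$. On $\fF_n$ we have the self-adjoint operator $\cL=R^{-1}-1$. We also have the closed operator $D$ from $\fF_n$ to $\fF_{n+1}$ determined by $DR$, and $D^*D=\cL$. By the Poincar\'e inequality, $P$ is still the projection onto $\ker\cL$, and $\cL\ge(1-P)/2$. A bounded sequence $F$ with $DF$ bounded defines a vector in the domain of $D$. Its image is the projection of the sequence $DF$ onto $\fF_{n+1}$.

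The operators $K_i$, $O_i^{t,\ell}$ and multiplications by bounded functions of $\gamma_i$ now commute exactly with $\cL$ and $D$. With $A_i=1+K_i$, Proposition \ref{p:K} and Lemma \ref{boch} give
\begin{equation}\label{low}
1\le A_i\le C,\qquad D\cL=(\cL+A_{n+1})D\quad\text{on }\fF_n .
\end{equation}
Applying this to $\cL^{-1}(1-P)\xi'$ we obtain the covariance formula
\begin{equation}\label{HS}
\la\xi,\xi'\ra=\la P\xi,P\xi'\ra+\la D\xi,(\cL+A_{n+1})^{-1}D\xi'\ra .
\end{equation}
We say that a vector has \emph{bounded energy} if its spectral measure for $\cL$ has bounded support.

\begin{lemma}\label{l:exp}
The operators $PD^k$ extend to bounded operators. Write $F_n=PD^nF$ for $F\in\fF_0$. Then $F_n$ is symmetric in the marked lines. If $F,G$ have bounded energy, then
\begin{equation}\label{exp}
\la F,G\ra=\sum_{n\ge0}\big\la F_n,A_n^{-1}(A_{n-1}+A_n)^{-1}\cdots(A_1+\dots+A_n)^{-1}G_n\big\ra ,
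\end{equation}
and the sum is finite.
\end{lemma}
\begin{proof}
By \eqref{low}, $D^k$ intertwines $\cL$ on $\fF_n$ with $\cL+A_{n+1}+\dots+A_{n+k}$. The latter operator commutes with $\cL$ and is at least $\cL+k$. So $D^k$ preserves bounded energy and annihilates vectors of energy below $k$. Likewise $PD^k$ intertwines $\cL$ with an operator of norm at most $Ck$. It therefore vanishes at energies above $Ck$, and it is bounded.

A vector $\xi$ of bounded energy lies in the range of $R^2$. By Lemma \ref{boch}, $D^2\xi$ is then represented by actual second differences, so it is symmetric in its last two variables. By induction $D^nF$ is symmetric.

Let $R_j=(\cL+A_j+\dots+A_n)^{-1}$ on $\fF_n$. By \eqref{HS}, \eqref{low} and induction, $\la F,G\ra$ is the sum of the terms of \eqref{exp} of order less than $n$ and the remainder $\la D^nF,R_n\cdots R_1D^nG\ra$. The remainder vanishes for large $n$.
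\end{proof}

\subsection{Identification of the coefficients}

Call $\xi\in\fF_n$ \emph{localized} if $\theta_\ell(\gamma_i)\xi\to\xi$ as $\ell\to\infty$, for each $i$. The localized vectors form a closed subspace, which reduces $\cL$. It also reduces each $K_i$. Indeed, $M_\eta$ is a uniform norm limit of polynomials in $B_\eta$, and $B_\eta$ enlarges supports in time by at most $\ell_0$.

The range of $P$ in $\cF_n$ is $L^2(\rho_n\lambda^{\otimes n})$, where $\rho_n(\Gamma)=\int\pi(\eta+\Gamma)d\eta$. These correlation functions satisfy $\rho_n(\gamma,\Gamma)=\vr_\Gamma(\gamma)\rho_{n-1}(\Gamma)$. Let $J$ be multiplication by $\sqrt{\rho_n}$, an isometry into $L^2(\lambda)^{\otimes n}$. On $L^2(\lambda)$, with no restriction on lifetimes, define
\[
U_*=U\sqrt{\vr_*},\qquad B_*=U_*1_\cB U_*^*,\qquad K_*=g1_\cA U_*^*(1+gB_*)^{-1}U_*1_\cA,\qquad \cC=(1+gU_*^*U_*)^{-1}.
\]
The maps $j_t=\sqrt{\vr_*}\,I_t$ are isometries, and
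\begin{equation}\label{free}
j_s^*j_t=e^{-|s-t|(\nu-\Delta)} .
\end{equation}
Hence $U_*$ is bounded, and the same computation shows that $\|U_*(1-\chi_\ell)\|\to0$. The Schur complement formula gives $(1+K_*)^{-1}=1_\cA\,\cC\,1_\cA$ on $L^2(\cA,\lambda)$.

\begin{lemma}\label{l:id}
On localized vectors in $\ran P$ we have $JK_i=K_{*,i}J$, where $K_{*,i}$ is $K_*$ acting on the $i$-th factor.
\end{lemma}
\begin{proof}
Let $\xi,\xi'\in\ran P$ be supported on lines living in $[-\ell,\ell]$. Fix the variables $\Gamma$ other than $\gamma_i$. By Proposition \ref{p:K} a), we have to evaluate
\[
g\,\bE_\Gamma\big\la U\vr^{\eta+\Gamma}\xi,\,M_{\eta+\Gamma}U\vr^{\eta+\Gamma}\xi'\big\ra .
\]
By slowness and the Poincar\'e inequality, $U\vr^{\eta+\Gamma}\xi$ may be replaced in mean square by its mean $U\vr_\Gamma\xi$. By \eqref{eq2},
\begin{equation}\label{sq}
\|U\theta_\ell(\sqrt{\vr_\Gamma}-\sqrt{\vr_*})\|=o(1),
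\end{equation}
so this mean may be replaced by $U_*\sqrt{\vr_\Gamma}\,\xi$. In the same way, $B_{\eta+\Gamma}\ph$ may be replaced by $B_*\ph$ whenever $\ph$ is independent of $\eta$ and supported in a fixed time interval. The operator $(1+gB_*)^{-1}$ preserves such supports up to arbitrarily small errors. So the resolvent identity allows us to replace $M_{\eta+\Gamma}$ by $(1+gB_*)^{-1}$. Integrating over $\Gamma$ gives
\[\la\xi,K_i\xi'\ra=\la J\xi,K_{*,i}J\xi'\ra\]
for all localized $\xi,\xi'\in\ran P$. Finally, $K_{*,i}J\xi'$ is a limit of vectors of the form $\theta_\ell1_\cA\sqrt{\vr_*}\,U^*\ph$ in the $i$-th variable. By \eqref{sq}, it is the image under $J$ of a localized vector. The claim follows.
\end{proof}

\begin{prop}\label{p:fock}
If $F,G\in\fF_0$ are in the domain of $D$ and $DF,DG$ are localized, then $F_n,G_n$ are localized and
\begin{equation}\label{iso}
\la F,G\ra=\sum_{n\ge0}\frac1{n!}\la JF_n,\cC^{\otimes n}JG_n\ra .
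\end{equation}
\end{prop}
\begin{proof}
The vector $F_n=PD^{n-1}(DF)$ is localized in its first variable, hence by symmetry in all of them. Suppose first that $F,G$ have bounded energy. By Lemma \ref{l:id}, the $A_i$ in \eqref{exp} may be replaced by the commuting operators $1+K_{*,i}$. We may then average the product over permutations of the variables. For positive numbers,
\[\sum_{\text{permutations}}\ \prod_{j=1}^n(a_j+\dots+a_n)^{-1}=\prod_{j=1}^na_j^{-1},\]
and \eqref{iso} follows. In general, approximate $F$ by $1(\cL\le k)F$. Its derivative $1(\cL+A_1\le k)DF$ is again localized. Since \eqref{iso} expresses an isometry and each map $F\mapsto F_n$ is bounded, it passes to the limit.
\end{proof}

Now let $F^t\in\fF_0$ come from a sequence of eigenvectors as in Proposition \ref{p:ap}. By \eqref{ap}, Proposition \ref{p:fock} applies to these vectors. Their coefficients live at time $t$, in the following sense.

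\begin{prop}\label{p:slice}
For $|t|<3$, the vector $JF^t_n$ lies in the range of $j_t^{\otimes n}$.
\end{prop}
\begin{proof}
The operator \eqref{Ot} annihilates $DF^t$ and commutes with $PD^{n-1}$. So $O_1^{t,\ell}F^t_n=0$. Similarly, $F^t_n$ vanishes unless $\gamma_1$ is alive at $t$. Let $\ell\ge4$ and $\xi=\theta_\ell^{\otimes n}F^t_n$, and write the variables as $(\gamma,\Gamma)$. The equation $O_1^{t,\ell}\xi=0$ says that $\theta_\ell(\gamma)[u^\eta(\gamma_t)\xi-v^\eta(\gamma_t)]$ tends to zero in $\cF_n$, where
\[
u^\eta(x)=\int\theta_\ell\,\vr^{\eta+\Gamma}d\lambda_{x,t},\qquad v^\eta(x)=\int\vr^{\eta+\Gamma}\xi\,d\lambda_{x,t}.
\]
We may replace $u^\eta,v^\eta$ by their $\bE_\Gamma$-means $u,v$. This follows from \eqref{slow}, the Poincar\'e inequality and the bound $\theta_\ell\vr^{\eta+\Gamma}\le C_\ell\vr_\Gamma$ from \eqref{comp}.

Restrict the integral defining $u$ to $|\gamma|\le1$. Then \eqref{comp}, \eqref{K2} and Jensen's inequality give $u\ge c$, with $c$ independent of $\ell$. Consequently
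\begin{equation}\label{rep}
\xi=\theta_\ell I_t\ph^t,\qquad\ph^t=\sqrt N\,v/u .
\end{equation}
By Cauchy-Schwarz, the norm of $\ph^t$ in $L^2(dx\otimes\rho_{n-1}\lambda^{\otimes(n-1)})$ is bounded independently of $\ell$.

Let $s<t<s'$, and let $\Pi_t=j_tj_t^*$ act on the first variable. Insert \eqref{rep} into $\la JF_n^s,JF_n^{s'}\ra$ and into $\la JF_n^s,\Pi_tJF_n^{s'}\ra$. In each expression, $\vr_\Gamma$ occurs between operators $I$ taken at different times. By \eqref{eq2} it may be replaced by $\vr_*$. By \eqref{free}, both expressions then equal $\la\ph^s,e^{-(s'-s)(\nu-\Delta)}\ph^{s'}\ra$, up to errors that vanish as $\ell\to\infty$. Hence
\[\la JF_n^s,(1-\Pi_t)JF_n^{s'}\ra=0.\]
By \eqref{cov}, $F^s$ depends continuously on $s$. Letting $s,s'\to t$ gives $(1-\Pi_t)JF_n^t=0$. The other variables follow by symmetry.
\end{proof}

\section{Proof of Theorem \ref{main}}\label{s:proof}

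By \eqref{free}, $U_*U_*^*$ is the space-time Fourier multiplier $b=2(p^2+\nu)/(p_0^2+(p^2+\nu)^2)$. Since $\cC=1-gU_*^*(1+gU_*U_*^*)^{-1}U_*$, the kernel $j_s^*\cC j_t$ has Fourier transform
\[\frac b{1+gb}=\frac{2(p^2+\nu)}{p_0^2+\eps(p)^2}.\]
Therefore
\begin{equation}\label{bog}
j_s^*\,\cC\,j_t=S(p)\,e^{-|s-t|\eps(p)},\qquad S(p)=\frac{p^2+\nu}{\eps(p)} .
\end{equation}

\emph{Part i).} Suppose the claim fails. Then there is a sequence $N\to\infty$, with sides $L$, momenta $p$ and eigenvalues $E\in\Spec(p)\cap[0,\zeta]$, such that $\operatorname{dist}(E,\Spec_B(p))\ge\delta$. Take corresponding eigenvectors, and choose $T$ and $F^t$ as in Proposition \ref{p:ap}. By \eqref{cov}, $F_0^t=0$. Define
\[
\alpha^t=\bigoplus_{n\ge1}\frac1{\sqrt{n!}}\,(S^{1/2}j_t^*)^{\otimes n}JF^t_n,\qquad
\cT=\bigoplus_{n\ge1}e^{E-\eps(p_1)-\dots-\eps(p_n)} .
\]
The operator $\cT$ is bounded and self-adjoint. Propositions \ref{p:fock} and \ref{p:slice}, with \eqref{cov} and \eqref{bog}, give
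\begin{equation}\label{one}
\la\alpha^s,\cT^{|s-t|}\alpha^t\ra=1\qquad(|s|,|t|<3).
\end{equation}
All our constructions are covariant under time reflection, so $\alpha^{-t}=\alpha^t$. They are also covariant under translations of $\Lambda$. So each component of $\alpha^t$ is represented by functions of total momentum $p$.

Apply \eqref{one} with $(s,t)=(-1,1)$, $(-2,2)$ and $(-1,2)$. This shows that $\cT\alpha^1$ and $\cT^2\alpha^2$ are unit vectors with inner product $1$, so they are equal. Hence $\|\cT\alpha^2\|^2=\la\alpha^2,\cT\alpha^1\ra=1$, and
\[
\|(\cT^2-1)\alpha^2\|^2=\|\cT^2\alpha^2\|^2-2\|\cT\alpha^2\|^2+\|\alpha^2\|^2=0 .
\]
On functions of total momentum $p$, however, $|\cT^2-1|\ge1-e^{-2\delta}$ by assumption. This contradicts $\|\alpha^2\|=1$.

\emph{Part ii).} We first prove a central limit theorem along an arbitrary sequence. Let $\xi=\sum_kI_{t_k}\ph_k$ be a finite sum, with $|t_k|<3$ and real $\ph_k$ satisfying $\|\ph_k\|_\infty\le CL^{-3/2}$. Let $\Xi$ be $\sum_{\gamma\in\eta}\xi(\gamma)$ minus its mean. By \eqref{tail}, $D\Xi=\xi$ is a localized vector in $\ran P$. By the Poincar\'e inequality, $\Xi$ is bounded in $\cF_0$.

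Since $\|\xi\|_\infty\to0$, we have $De^{iu\Xi}=iu\xi e^{iu\Xi}+o(1)$ in $\cF_1$. So \eqref{HS} gives, in the limit,
\[
\bE\,\Xi e^{iu\Xi}=iu\,\bE\Big[e^{iu\Xi}\int\vr^\eta\,\xi\,A_1^{-1}\xi\,d\lambda\Big].
\]
We may insert $\theta_\ell$ in the inner integral at an arbitrarily small cost. Then \eqref{slow} and the Poincar\'e inequality allow us to replace the integral by its mean. The limiting characteristic function therefore solves the differential equation of a Gaussian with variance $\la\xi,A_1^{-1}\xi\ra$. By \eqref{eq1} we have $J\xi=\sqrt{\vr_*}\,\xi$. By Lemma \ref{l:id} and \eqref{bog}, the variance is
\begin{equation}\label{clt}
\sum_{k,l}\la\ph_k,S\,e^{-|t_k-t_l|\eps}\ph_l\ra .
\end{equation}
As $T$ may be taken arbitrarily large, the same limit law holds under $\bP_\infty$.

Suppose now that ii) fails along a sequence, at points $E=\sum_{i\le n}\eps(p_i)\le\zeta$. We may assume $\delta<\nu$. Since $\eps(q)\ge q^2+\nu$, we may also assume that $n$ is constant, that the $p_i$ converge, and that the pattern of relations $p_i=\pm p_j$ is constant. Consider the centered density modes
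\[\hat\rho_q(X)=(NL^3)^{-1/2}\sum_{x\in X}e^{iq\cdot x}-\text{mean},\qquad q=\pm p_i.\]
By \eqref{clt}, they converge in law to Ornstein-Uhlenbeck processes with rates $\lim\eps(p_i)$. These are independent, apart from the relation $\hat\rho_{-q}=\overline{\hat\rho_q}$. The Wick product of $\hat\rho_{p_1},\dots,\hat\rho_{p_n}$ is a non-zero eigenfunction of the limiting process, with decay rate $\lim E$.

Let $f$ be this polynomial multiplied by a continuous, compactly supported cutoff in $\sum_i|\hat\rho_{p_i}|^2$. Then $f\Psi$ has momentum $p=\sum_ip_i$. The ratio
\[\|(e^{-(H-E_0)}-e^{-E})f\Psi\|\,/\,\|f\Psi\|\]
is determined by correlations of $f(X_t)$ at $t=0,1,2$. Its limit is arbitrarily small if the cutoff is large. So $H-E_0$ has an eigenvalue at momentum $p$ within $\delta$ of $E$. This eigenvalue is non-zero because $E\ge\nu$, a contradiction. \qed

\begin{proof}[Proof of Corollary \ref{landau}]
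We have $\eps(q)\ge\max(\eps(0),\sqrt{2g}\,|q|)$. So every point of $\Spec_B(p)$ is at least $\max(\eps(0),\sqrt{2g}\,|p|)$. Part i), with $\delta\eps(0)$ in place of $\delta$, gives \eqref{LC}. As $L\to\infty$, $\min\Spec_B(p_L)$ converges to the infimum of $\sum_i\eps(p_i)$ over $p_i\in\bR^3$ with sum $p$. This infimum lies between $\sqrt{2g}\,|p|$ and $n\eps(p/n)$, for every $n$. Letting $\nu\to0$ and then $n\to\infty$, we obtain \eqref{triple} from Theorem \ref{main}.
\end{proof}

\section{Analysis of the short lines}\label{s:short}

In this section we prove Proposition \ref{p:tail}. Fix $\ell_0$ and a background $\eta$, and write
\[\vr_\omega(\gamma)=\nu^2e^{\mu|\gamma|-\Phi(\gamma,\eta+\omega)},\]
so that $\vr^\eta=\bE^\eta\vr_\omega$.

\subsection{Mean-field approximation}

Under $\bE^\eta$, the conditional intensity of $\omega$ is $\vr_\omega\le\nu^2e^{g\ell_0}$. The operator $K$ of Lemma \ref{boch} for this process has quadratic form $\la\vr_\omega\xi,m\vr_\omega\xi\ra_{L^2(\lambda)}$. By Lemma \ref{two}, this form is at least $-o(1)\int\vr_\omega|\xi|^2d\lambda$. Hence, for large $N$,
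\begin{equation}\label{PB}
\Var^\eta Y\le2\,\bE^\eta\int_\cB\vr_\omega(\gamma)\,|Y(\omega+\gamma)-Y(\omega)|^2\lambda(d\gamma).
\end{equation}

\begin{lemma}\label{l:sa}
Let $\vr\ge0$ with $\sup_{x,t}\int\vr\,d\lambda_{x,t}\le C$, and let $\xi=\chi_\ell\xi$. Then
\begin{equation}\label{sa}
\int\vr(\gamma')\Big(\int m(\cdot,\gamma')|\xi|\,d\lambda_{x,t}\Big)^2\lambda(d\gamma')\le\frac{C_\ell}{\sqrt N}\int|\xi|^2d\lambda_{x,t}.
\end{equation}
\end{lemma}
\begin{proof}
The left side is the quadratic form of the kernel $q(\gamma,\tilde\gamma)=\int\vr\,m(\gamma,\cdot)m(\tilde\gamma,\cdot)\,d\lambda$ on $L^2(\chi_\ell\lambda_{x,t})$. By \eqref{K1}, $q\le C_\ell$. Next,
\[
\int\chi_\ell\,m(\cdot,\gamma')\,d\lambda_{x,t}\le\ell^2\int_{|s-t|\le\ell}(h_{|s-t|}*V_N)(\gamma'_s-x)\,ds ,
\]
where $s$ is restricted to the lifetime of $\gamma'$. In $L^2(\vr\lambda)$ the integrand has norm at most
\[C\sqrt N\,\|h_{|s-t|}\|_2\|V_N\|_1\le CN^{-1/2}(1+|s-t|^{-3/4}).\]
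By Minkowski's inequality, $\iint q\le C_\ell/N$. So the Hilbert-Schmidt norm of $q$ is at most $C_\ell N^{-1/2}$.
\end{proof}

Jensen's inequality and \eqref{K1} give $\bE^\eta e^{-\Phi(\gamma,\omega)}\ge e^{-C|\gamma|}$. This proves the first part of \eqref{comp}. Together with \eqref{PB} and \eqref{sa} it yields
\begin{equation}\label{varB}
\Var^\eta\int\vr_\omega\,\xi\,d\lambda_{x,t}\le\frac{C_\ell}{\sqrt N}\int\vr^\eta|\xi|^2d\lambda_{x,t}\qquad(\xi=\chi_\ell\xi).
\end{equation}

For an arbitrary line $\gamma$, let $Y=\int_\cB\vr_\omega\,m(\gamma,\cdot)\,d\lambda$ and $Q(\gamma)=\bE^\eta Y$. Let $G_u=\prod_{\gamma'\in\omega}(1-u\,m(\gamma,\gamma'))$ for $0\le u\le1$. By the definition of the conditional intensity, $\partial_u\bE^\eta G_u=-\bE^\eta[YG_u]$. Since $0\le G_u\le1$, integration gives
\begin{equation}\label{mf}
\big|\bE^\eta e^{-\Phi(\gamma,\omega)}-e^{-Q(\gamma)}\big|\le\bE^\eta|Y-\bE^\eta Y| .
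\end{equation}
We can write
\begin{equation}\label{Yrep}
Y=\iint dt\,dx\,NV_N(\gamma_t-x)\int_\cB\vr_\omega\,\frac{m(\gamma,\cdot)}{\Phi(\gamma,\cdot)}\,d\lambda_{x,t},
\end{equation}
where $0\le m/\Phi\le1$. By \eqref{varB} and Minkowski's inequality, the right side of \eqref{mf} is at most $C|\gamma|N^{-1/4}$.

If $\gamma=\sigma\sigma'$, then \eqref{K2} gives $Q(\gamma)=Q(\sigma)+Q(\sigma')+O(1/N)$. Also $Q(\gamma)\le C|\gamma|$. Hence, for $|\gamma|\le\ell_0$ and $N$ large depending on $\ell_0$,
\begin{equation}\label{mult}
\tfrac12\,w^\eta(\sigma)w^\eta(\sigma')\le w^\eta(\sigma\sigma')\le2\,w^\eta(\sigma)w^\eta(\sigma'),\qquad w^\eta(\gamma)\le2e^{g|\gamma|-Q(\gamma)} .
\end{equation}

\subsection{Proof of Proposition \ref{p:tail}}

The main point is a bound that does not depend on $\ell_0$. It holds because a large partition function would force a large density of short lines, which would in turn suppress it.

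\begin{lemma}\label{l:max}
Let $[t_0,t_0+\ell_0]\subset[-T,T]$ be disjoint from $[-3,3]$. For $t$ in this interval put $\ph(x,t)=\int_{t_0}^tZ^\eta(x;t,s)\,ds$. If $N$ is large depending on $\ell_0$, then $\ph\le C_0$, with $C_0$ depending only on $V$ and $\nu$.
\end{lemma}
\begin{proof}
In this proof, constants are independent of $\ell_0$. Let $\bar\ph=\sup\ph<\infty$. We may assume $\bar\ph\ge12e^{3g}$. Choose $(x,t)$ with $\ph(x,t)\ge\bar\ph/2$. The times $s\ge t-3$ contribute at most $3e^{3g}\le\bar\ph/4$, so in particular $t-3>t_0$.

Let $k(y)$ be the integral of $w^\eta$ over unnormalized Brownian bridges from $(y,t-2)$ to $(x,t)$. Dropping the interaction on all or part of the bridge, we find
\begin{equation}\label{kb}
k(y)\le Ch_2(x-y),\qquad k(y)\le CZ^\eta(y;t-2,s)\quad\text{for }s\in[t-2,t-1].
\end{equation}
Let $d\sigma$ be Wiener measure on paths over $[t-3,t-2]$, with Lebesgue measure for the starting point. Define the measure
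\[
\beta(d\sigma)=\ph(\sigma_{t-3},t-3)\,w^\eta(\sigma)\,k(\sigma_{t-2})\,d\sigma .
\]
Cut the paths contributing to $\ph(x,t)$ at the times $t-3$ and $t-2$. By \eqref{mult}, $\beta$ has total mass at least $\bar\ph/16$. Moreover
\begin{equation}\label{bup}
\beta(d\sigma)\le C\bar\ph\,e^{-Q(\sigma)}h_2(x-\sigma_{t-2})\,d\sigma,\qquad\text{so that}\qquad\int Q\,d\beta\le C\bar\ph .
\end{equation}
All lines with $t_-\in[t_0,t-3]$ and $t_+\in[t-2,t-1]$ belong to $\cB$. Keep only these lines in the definition of $Q$. Then \eqref{mult} and the second bound in \eqref{kb} give $Q(\sigma)\ge cN\int m(\sigma,\cdot)\,d\beta$. Thus
\begin{equation}\label{quad}
N\iint m\,d\beta\,d\beta\le C\bar\ph .
\end{equation}

To bound the left side from below, restrict the paths to subintervals $[t_-,t_+]\subset[t-3,t-2]$, which can only decrease $m$. Integrate over $t_\pm$, and let $\xi$ be the density of the resulting measure with respect to $\lambda$. By \eqref{bup}, $N\|\xi\|^2\le C\bar\ph^2$. Also
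\[\sqrt N\,U\xi(y,s)=(s-t+3)(t-2-s)\,\beta_s(y),\]
where $\beta_s$ is the density of $\sigma_s$ under $\beta$. It has mass at least $\bar\ph/16$ and is bounded by $C\bar\ph\,h_{t-s}(x-\cdot)$. So a ball of fixed radius carries mass at least $\bar\ph/32$, and $\|\beta_s\|_2\ge c\bar\ph$. Lemma \ref{two}, with $\ell=1$, now bounds the left side of \eqref{quad} below by $c\bar\ph^2$. Hence $\bar\ph\le C$.
\end{proof}

Lengthening a path by at most one unit of time multiplies $Z^\eta$ by at most $e^g$. So Lemma \ref{l:max} implies $Z^\eta(x;t,s)\le C_1$ for $t_0\le s\le t\le t_0+\ell_0$ and for every background, with $C_1$ independent of $\ell_0$. By \eqref{fact}, $Z^\eta(x;t,t_0)\le C_1Z^\eta(x;t,s)$. Integrating over $s$ gives
\begin{equation}\label{small}
Z^\eta(x;t_0+\ell_0,t_0)\le C_0C_1/\ell_0 .
\end{equation}
By time reflection, the same bound holds in the forward direction.

In Section \ref{s:K} we need a variant in which one extra line $\gamma^\circ$ repels $\omega$ but not $\gamma$. Set
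\[w^{\eta,\gamma^\circ}(\gamma)=e^{\mu|\gamma|-\Phi(\gamma,\eta)}\,\bE^{\eta+\gamma^\circ}e^{-\Phi(\gamma,\omega)},\]
and define $Z^{\eta,\gamma^\circ}$ accordingly. We allow $\gamma^\circ$ to be absent. Consider a time interval of length $\ell_0+1$ that does not meet $[-3,3]$. Drop all interactions during the unit of time next to the fixed endpoint. On the rest of the path use $1\le e^{-\Phi(\gamma,\gamma^\circ)}+\Phi(\gamma,\gamma^\circ)$. By \eqref{small} and \eqref{kato},
\[
Z^{\eta,\gamma^\circ}\le e^g\Big(\frac{C_0C_1}{\ell_0}+e^{g\ell_0}\int_1^{\ell_0+1}\kappa\,ds\Big)\le\frac12,
\]
if we first fix $\ell_0\ge6$ large and then take $N$ large.

Cut an arbitrary interval into blocks of length $\ell_0+1$ and a remainder. At most three blocks meet $[-3,3]$. The identity \eqref{fact} holds also in the presence of $\gamma^\circ$. We obtain
\begin{equation}\label{ghost}
Z^{\eta,\gamma^\circ}(x;t,t')\le Ce^{-c|t-t'|},\qquad\int(1+|\gamma|)^2w^{\eta,\gamma^\circ}d\lambda_{x,t}\le C ,
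\end{equation}
where the second bound follows from the first by cutting at time $t$. This contains \eqref{tail}.

Finally, under $\bE_\Gamma$ the process $\eta$ has intensity $\vr_\Gamma$. So $\bE_\Gamma\Phi(\gamma,\eta)\le C|\gamma|$, by \eqref{K1} and \eqref{tail}. Jensen's inequality gives the last part of \eqref{comp}. \qed

\section{Analysis of $K_\eta$ and of the mean intensities}\label{s:K}

\subsection{Proof of Proposition \ref{p:K}}

Let $Y_\xi=\int\vr_\omega\xi\,d\lambda$. Adding a line $\gamma$ to $\omega$ changes $Y_\xi$ by $-(m\vr_\omega\xi)(\gamma)$. Since
\[\vr^\eta(\gamma)\vr^{\eta+\gamma}(\gamma')=(1-m(\gamma,\gamma'))\,\bE^\eta[\vr_\omega(\gamma)\vr_\omega(\gamma')],\]
we have
\begin{equation}\label{Kform}
\la\xi,K_\eta\xi'\ra_\eta=\bE^\eta\la\vr_\omega\xi,m\vr_\omega\xi'\ra_{L^2(\lambda)}-\Cov^\eta(Y_\xi,Y_{\xi'}).
\end{equation}

\emph{Step 1. Long lines.} Let $k(\gamma,\gamma')=m(\gamma,\gamma')+\int_\cB m(\gamma,\cdot)m(\gamma',\cdot)\,d\lambda$. The first term of \eqref{Kform} is bounded by
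\begin{equation}\label{abs}
\iint\bE^\eta[\vr_\omega(\gamma)\vr_\omega(\gamma')]\,k(\gamma,\gamma')\,|\xi(\gamma)|\,|\xi'(\gamma')|\,\lambda(d\gamma)\lambda(d\gamma').
\end{equation}
By \eqref{PB}, $\Var^\eta Y_\xi$ is bounded by a constant times \eqref{abs} with $\xi'=\xi$. The expectation in \eqref{abs} equals $\nu^2\vr^\eta(\gamma)w^{\eta,\gamma}(\gamma')$. By \eqref{K1} and \eqref{ghost},
\[\int(1+|\gamma'|)^2w^{\eta,\gamma}(\gamma')\,k(\gamma,\gamma')\,\lambda(d\gamma')\le C|\gamma|.\]
The Schur test with weight $(1+|\gamma|)^2$ therefore bounds \eqref{abs} by
\[C\,\|(1+|\gamma|)^{-1/2}\xi\|_\eta\,\|(1+|\gamma|)^{-1/2}\xi'\|_\eta.\]
We conclude that
\begin{equation}\label{bes}
\Var^\eta Y_\xi\le C\|\xi\|_\eta^2,\qquad\|K_\eta\|\le C,\qquad\|K_\eta-\chi_\ell K_\eta\chi_\ell\|\le C\ell^{-1/2}.
\end{equation}

\emph{Step 2. Screening.} Let $\ell\ge\ell_0$ and let $\xi=\chi_\ell\xi$ be a function on $\cA\cup\cB$. By \eqref{comp}, $\|\vr_\omega\xi\|_{L^2(\lambda)}\le C_\ell\|\xi\|_\eta$. So Lemma \ref{two} and \eqref{varB}, integrated over $(x,t)$, give
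\begin{equation}\label{lin}
\bE^\eta\big\|\chi_\ell\big(m\vr_\omega\xi-gU^*U\vr^\eta\xi\big)\big\|^2_{L^2(\lambda)}\le o(1)\,\|\xi\|_\eta^2 .
\end{equation}
Now let $\xi,\xi'$ be normalized and supported on lines of $\cA$ of length at most $\ell$. Put $\ph=U\vr^\eta\xi$ and $\ph'=U\vr^\eta\xi'$. By \eqref{lin}, the first term of \eqref{Kform} is $g\la\ph,\ph'\ra+o(1)$. To compute the covariance, set
\[
\psi=-g1_\cB U^*M_\eta\ph',\qquad G=\sum_{\gamma\in\omega}\psi(\gamma)-Y_\psi .
\]
Thus $G=D^*\psi$ for the process $\omega$. By \eqref{lin}, adding a line to $\omega$ changes $G$ by
\[\psi+gU^*U\vr^\eta\psi=-gU^*\ph',\]
up to $o(1)$ in mean square. It changes $Y_{\xi'}$ by the same amount. By \eqref{PB}, $\Var^\eta(Y_{\xi'}-G)=o(1)$. Using $G=D^*\psi$ and \eqref{lin} once more, we get
\[
\Cov^\eta(Y_\xi,Y_{\xi'})=-g\la\ph,U\vr^\eta\psi\ra+o(1)=g^2\la\ph,B_\eta M_\eta\ph'\ra+o(1).
\]
Since $1-gB_\eta M_\eta=M_\eta$, the form \eqref{Kform} equals $g\la\ph,M_\eta\ph'\ra+o(1)$. With \eqref{bes}, this proves a).

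\emph{Step 3. Proof of b).} Let $Y=\int\vr_\omega\xi\,d\lambda_{x,t}$. Then
\[
\int(\vr^{\eta+\gamma'}-\vr^\eta)\,\xi\,d\lambda_{x,t}=-\bE^{\eta+\gamma'}\int m(\cdot,\gamma')\vr_\omega\xi\,d\lambda_{x,t}+\frac{\Cov^\eta(\vr_\omega(\gamma'),Y)}{\vr^\eta(\gamma')}.
\]
For the first term use $\chi_\ell\vr_\omega\le C_\ell\sqrt{\vr^\eta}$ and \eqref{sa}, with $\vr=\vr^\eta$. Pairing the second term with $\xi'\in L^2(\cA,\vr^\eta\lambda)$ gives $\Cov^\eta(Y_{\xi'},Y)$. By \eqref{bes}, its squared norm is at most $C\Var^\eta Y$, and \eqref{varB} concludes the proof. \qed

\subsection{Proof of Proposition \ref{p:eq}}

Combine \eqref{varB} with \eqref{slow} and the Poincar\'e inequality for $\eta$. For the full process $\bP_T$ we obtain
\begin{equation}\label{varF}
\Var\int\vr_\omega\,\xi\,d\lambda_{x,t}\le C_\ell N^{-1/2}\qquad(|\xi|\le\chi_\ell).
\end{equation}
The derivation of \eqref{mf} and \eqref{Yrep} applies to $\bP_T$, with $\cB$ replaced by the set of all lines in $[-T,T]$. By \eqref{K1} and \eqref{tail}, lines longer than $\ell'$ contribute at most $C|\gamma|/\ell'$ to the mean of $Y$. The other lines are controlled by \eqref{varF}. Therefore, uniformly for $|\gamma|\le2\ell$,
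\begin{equation}\label{sc}
\vr_\emptyset(\gamma)=\nu^2e^{\mu|\gamma|-(m\vr_\emptyset)(\gamma)}+o(1).
\end{equation}

The function $\vr_\emptyset$ is invariant under translations of $\Lambda$. Let $r=\int\vr_\emptyset\,d\lambda_{x,0}$, so that $rN$ is the particle density. By \eqref{tail}, $r\le C$. By the choice of $T$ and \eqref{tail}, $\int\vr_\emptyset\,d\lambda_{x,t}=r+o(1)$ for $|t|\le\ell$.

Apply Lemma \ref{two} to $\theta_{\ell'}\vr_\emptyset$, whose squared norm is at most $C_{\ell'}NL^3$. The error is a translation invariant function. On the lines alive at $t$, its squared norm in $L^2(\lambda)$ is thus $NL^3$ times its squared norm in $L^2(\lambda_{x,t})$. Letting $N\to\infty$ and then $\ell'\to\infty$, we find
\[\int\theta_\ell\,\big|m\vr_\emptyset-gr|\gamma|\big|^2d\lambda_{x,t}=o(1).\]
Insert this into \eqref{sc} and integrate, using \eqref{tail} again. Every limit point of $r$ satisfies
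\[
r=\nu^2\int_0^\infty s\,e^{(\mu-gr)s}\,ds .
\]
The right side is non-increasing in $r$, and it equals $1$ at $r=1$ because $\mu=g-\nu$. Hence $r\to1$, and
\begin{equation}\label{n0}
\int\theta_\ell\,|\vr_\emptyset-\vr_*|\,d\lambda_{x,t}=o(1).
\end{equation}

For general $\Gamma$, let $G=\prod_{\gamma'\in\Gamma}e^{-\Phi(\gamma',\eta+\omega)}$. Then
\[\vr_\Gamma(\gamma)=e^{-\Phi(\gamma,\Gamma)}\,\bE[\vr_\omega(\gamma)G]\,/\,\bE G.\]
We have $0\le G\le1$, and $\bE G\ge c_\ell$ by Jensen's inequality. Testing against all $|\xi|\le\theta_\ell$ and using \eqref{varF} gives
\[\int\theta_\ell\,\big|\vr_\Gamma-e^{-\Phi(\cdot,\Gamma)}\vr_\emptyset\big|\,d\lambda_{x,t}=o(1).\]
Moreover, by \eqref{kato},
\[\int dy\,h_\delta(x-y)\int\theta_\ell\,\Phi(\cdot,\Gamma)\,d\lambda_{y,t}\le C_\ell\int_\delta^{\delta+2\ell}\kappa\,ds=o(1).\]
With \eqref{n0}, these two bounds prove \eqref{eq1}.

The kernel $k(x,y)$ of $I_s^*\vartheta I_t$ satisfies
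\[0\le k(x,y)\le C_\ell\,h_{|s-t|}(x-y),\qquad\int k(x,y)\,dx\le\int\vartheta\,d\lambda_{y,t}.\]
For $|s-t|\ge\delta$, the row integrals of $kk^*$ are therefore $o(1)$, by \eqref{eq1}. This is the first claim of \eqref{eq2}. The second follows from $\|U\vartheta U^*\|\le\sup_s\int\|I_s^*\vartheta I_t\|\,dt\le C_\ell\delta+o(1)$, since $\delta$ is arbitrary. \qed

\appendix
\section{The Mayer kernel of two lines}\label{s:two}

\begin{proof}[Proof of Lemma \ref{two}]
All lines have length at most $\ell$, and constants may depend on $\ell$. Let $\xi,\xi'\in L^2(\lambda)$ be normalized. Divide time into intervals $[k\tau,(k+1)\tau]$, with $\tau\le1$ fixed. Let $m_k$ be the Mayer kernel of the interaction during the $k$-th interval.

We have $0\le\sum_km_k-m\le\sum_{k<l}m_km_l$. By \eqref{K2} and the Schur test, this difference has norm at most $C/(N\tau)$. The terms of $\sum_km_k$ in which one of the two lines begins or ends during the $k$-th interval have total norm at most $C\tau$, by \eqref{K1} and the Schur test. It remains to study $\sum_k\la1_k\xi,m_k1_k\xi'\ra$, where $1_k$ indicates that the line lives throughout the $k$-th interval.

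Let $\mathsf E_k$ be conditional expectation given the lifetime and the path up to time $k\tau$. In the $k$-th term, $\xi$ may be replaced by $\mathsf E_{k+1}\xi$. We have $\|m_k\|\le C\tau$ and, by orthogonality of martingale differences,
\[
\sum_k\|1_k(\mathsf E_{k+1}-\mathsf E_k)\xi\|^2\le1,\qquad\sum_k\|1_k\xi\|^2\le\ell/\tau .
\]
So we may replace $\xi,\xi'$ by $\mathsf E_k\xi,\mathsf E_k\xi'$, at a total cost $C\sqrt\tau$. Then the Brownian increments over the $k$-th interval can be integrated out. With $u_k=I_{k\tau}^*1_k\xi$ and $u_k'=I_{k\tau}^*1_k\xi'$, we get
\begin{equation}\label{red}
\la\xi,m\xi'\ra=\sum_k\la u_k,N(1-\psi_\tau)*u'_k\ra+O\Big(\sqrt\tau+\frac1{N\tau}\Big),\qquad\psi_s=e^{-s(-2\Delta+V_N)}1 .
\end{equation}
Here $\sum_k\|u_k\|^2\le C/\tau$.

By Duhamel's formula, $N(1-\psi_\tau)=\int_0^\tau h_{2s}*(NV_N\psi_{\tau-s})\,ds$. In the Feynman-Kac formula for $\psi_s$, the times beyond $b/N^2$ contribute at most $C(b^{-1/2}+N^{-1})$, by \eqref{kato}. Before that time, periodic images are negligible. Hence $\psi_s(x/N)\to f_0(x)$ for each $s>0$, uniformly in $L\ge1$. So $NV_N\psi_s$ is supported in a ball of radius $C/N$, and its mass tends to $\int Vf_0=g$. It follows that
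\[
\Big\|N(1-\psi_\tau)-g\int_0^\tau h_{2s}\,ds\Big\|_1=o(1).
\]

The same time slicing applies to $gU^*e^{\delta\Delta}U$, whose kernel is $(g/N)\int h_\delta(\gamma_t-\gamma'_t)\,dt$. The errors are uniform in $\delta$. Letting $\delta\to0$ gives
\[
g\la U\xi,U\xi'\ra=g\sum_k\int_0^\tau\la u_k,h_{2s}*u_k'\ra\,ds+O(\sqrt\tau).
\]
Compare this with \eqref{red}, and let first $N\to\infty$ and then $\tau\to0$.
\end{proof}

\end{document}
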